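\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}\newcommand\cO{\mathcal O}
\newcommand\cX{\mathcal X}\newcommand\cH{\mathcal H}
\newcommand\scK{\mathscr K}\newcommand\scQ{\mathscr Q}
\newcommand\scU{\mathscr U}\newcommand\scV{\mathscr V}
\newcommand\CC{\mathbb C}\newcommand\QQ{\mathbb Q}\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}\newcommand\PP{\mathbb P}
\newcommand\rH{\mathrm H}\newcommand\fa{\mathfrak a}\newcommand\fg{\mathfrak g}
\newcommand\fm{\mathfrak m}\newcommand\cEnd{\mathcal{E}nd}
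\DeclareMathOperator{\bdc}{D^b}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SH}{SH}\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Kum}{Kum}

\title{Derived isogenies between hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F08 (primary), 14J42, 14F22 (secondary)}

\begin{document}

\begin{abstract}
Two smooth projective varieties are derived isogenous if a chain of twisted derived equivalences connects them. Huybrechts determined the derived isogeny classes of K3 surfaces, and Li, Lu and Tang those of abelian varieties. We treat hyper-K\"ahler manifolds of arbitrary deformation type with $b_2\geq5$. We show that two projective manifolds of the same type are derived isogenous whenever their rational second cohomology groups are Hodge isometric, subject to a sign condition in one residual case. For all known deformation types this is a complete classification. The Fourier--Mukai kernels come from Lagrangian fibrations, whose singular fibres we control by a quantization at a $p$-th root of unity.
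\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Derived isogenies}

Smooth complex projective varieties $X$ and $Y$ are called \emph{derived isogenous} if there are smooth projective varieties $X=X_0,X_1,\dots,X_m=Y$, classes $\alpha_i,\beta_i\in\Br(X_i)$, and equivalences
\[
\bdc(X_i,\alpha_i)\simeq\bdc(X_{i+1},\beta_{i+1}),\qquad 0\le i<m.
\]
The notion is most interesting when the canonical bundle is trivial. Huybrechts \cite{Huy19} proved that two K3 surfaces are derived isogenous exactly when their rational second cohomology groups are Hodge isometric. Li and Zou \cite{LZ25} for surfaces, and Li, Lu and Tang \cite{LLT25} in general, proved that two abelian varieties of dimension at least two are derived isogenous exactly when they are \emph{principally isogenous}, that is, related by an isogeny of square degree.

The next factors of the Beauville--Bogomolov decomposition are the hyper-K\"ahler manifolds. They have not been classified, so a general theorem cannot rely on moduli spaces of sheaves or on any other explicit model. We prove such a theorem.

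We equip $\rH^2(X,\QQ)$ with the Beauville--Bogomolov form $q$. An isometry $\varphi\colon\rH^2(X,\QQ)\to\rH^2(Y,\QQ)$ is called \emph{proper} if, for some parallel transport operator $\tau$ from $Y$ to $X$, one of $\pm\tau\varphi$ lies in the identity component of $\mathrm O(\rH^2(X,\RR))$.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be deformation equivalent projective hyper-K\"ahler manifolds of dimension $2n$ with $b_2\ge5$.
\begin{enumerate}[(1)]
\item Suppose that there is a Hodge isometry $\varphi\colon\rH^2(X,\QQ)\to\rH^2(Y,\QQ)$. Then $X$ and $Y$ are derived isogenous, provided that at least one of the following holds:
\begin{enumerate}[(a)]
\item $b_2$ is even;
\item the Picard number of $X$ is at least two;
\item some monodromy operator of $\rH^2(X,\ZZ)$ has determinant $-1$;
\item $\varphi$ is proper.
\end{enumerate}
\item Conversely, if $X$ and $Y$ are derived isogenous and $n$ or $b_2$ is odd, then there is a Hodge isometry $\rH^2(X,\QQ)\cong\rH^2(Y,\QQ)$.
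\end{enumerate}
\end{theorem}

The substance is part (1). Part (2) follows from the work of Taelman \cite{Tae23}. All known deformation types satisfy the side conditions of both parts.

\begin{corollary}\label{cor:known}
Let $X$ and $Y$ be projective and of the same type, one of $\mathrm{K3}^{[n]}$, $\Kum_n$, $\mathrm{OG6}$ or $\mathrm{OG10}$. Then $X$ and $Y$ are derived isogenous if and only if $\rH^2(X,\QQ)$ and $\rH^2(Y,\QQ)$ are Hodge isometric.
\end{corollary}

The links in our chains are of a very concrete kind. In particular we obtain the following existence result, of which Proposition \ref{prop:deform} is the precise form.

\begin{theorem}\label{thm:partner}
Let $Y$ be a projective hyper-K\"ahler manifold with $b_2\geq5$. There are a projective deformation $Z$ of $Y$ and an equivalence $\bdc(Y,\alpha)\simeq\bdc(Z,\beta)$ whose kernel is a twisted vector bundle.
\end{theorem}

\begin{remark}
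The closest earlier results concern particular deformation types.
\begin{itemize}
\item \textbf{Type $\mathrm{K3}^{[n]}$.} Following Buskin \cite{Bus19}, Markman \cite{Mar24} deformed locally free kernels on products of Hilbert schemes along twistor lines. Kapustka and Kapustka \cite{KK23} observed that the deformed kernels still give equivalences; see also \cite{MSYZ25}. Corollary \ref{cor:known} for this type is essentially contained in these papers, and \S\ref{sec:isogeny} uses their deformation method.
\item \textbf{Type $\mathrm{OG10}$.} Hartlieb and Shah \cite{HS26} obtained twisted equivalences with hyperholomorphic kernels from Poincar\'e sheaves on two transverse Lagrangian fibrations. The use of two fibrations in \S\ref{sec:bundle} follows the same plan.
\end{itemize}
What we add is a construction of the initial kernel that needs no description of the fibres in codimension two or more, and no assumption on their polarization type.
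\end{remark}

\begin{remark}
For unknown deformation types we use the recent proofs of the SYZ conjecture \cite{EM26,OAI26a} and of the fact that the base of a Lagrangian fibration is a projective space \cite{OAI26b}. They enter only through Proposition \ref{prop:model}, and both statements were already established for the known types. We do not know whether part (1) of Theorem \ref{thm:main} holds when (a)--(d) all fail. When $n$ and $b_2$ are both even, the proof of part (2) gives only a Hodge similitude of the transcendental parts.
\end{remark}

\subsection{Applications}

For generalized Kummer varieties, the classification agrees with the one for abelian varieties.

\begin{corollary}\label{cor:kummer}
Let $A$ and $A'$ be complex abelian surfaces and $n\ge2$. Then $\Kum_n(A)$ and $\Kum_n(A')$ are derived isogenous if and only if $A$ and $A'$ are principally isogenous.
\end{corollary}

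A derived isogeny also compares cycles modulo rational equivalence, in all codimensions at once.

\begin{corollary}\label{cor:chow}
In the situation of Theorem \ref{thm:main}(1), there are mutually inverse correspondences in $\mathrm{CH}^*(X\times Y)_\QQ$ and $\mathrm{CH}^*(Y\times X)_\QQ$, in general of mixed degree. In particular, the Chow motive of $X$ is finite-dimensional, or of abelian type, if and only if that of $Y$ is.
\end{corollary}

\subsection{Idea of the proof}

We choose a manifold $X$ in the deformation class with two Lagrangian fibrations. On the smooth fibres of one of them, $f\colon X\to B$, convolution with a suitable semihomogeneous bundle is an autoequivalence. The main task is to extend it to $X$.

\subsubsection*{1. Azumaya algebras}
For infinitely many primes $p$, we lift the Frobenius pushforward of the structure sheaf of a reduction of $X$ to an Azumaya algebra $\cA$ of degree $p^n$. The Cartier isomorphism gives $Rf_*\cA=Rf_*\cO_X$. Thus $\cA$ is simple on every fibre, however singular.

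\subsubsection*{2. Extension of the convolution}
A moduli space extends the convolution over the general singular fibres, and we take the direct image of its kernel across the remaining ones. The resulting functor sends infinitely many line bundles to sheaves whose endomorphism algebras agree, locally on $B$, with the algebras of Step 1. This forces the functor to be an equivalence.

\subsubsection*{3. Deformation}
The composition of the equivalences attached to the two fibrations has a stable reflexive kernel. The slices of its singular locus are both symplectic and coisotropic, so the kernel is locally free. We deform it along twistor lines and determine the group generated by the isometries so obtained.

\subsection{Conventions}
Hyper-K\"ahler manifolds are compact and irreducible. We assume $n\geq2$, the case of K3 surfaces being known. We write $v(E)=\ch(E)\sqrt{\mathrm{td}}$, and $\Phi^{\rH}$ for the action of an integral functor $\Phi$ on cohomology. Kernels act from the first factor to the second. The slope of a pure sheaf is defined by the two leading coefficients of its Hilbert polynomial. A subscript $0$ on an Azumaya algebra denotes its traceless part.

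\section{Preliminaries on Lagrangian fibrations}\label{sec:prelim}

In this section we fix the manifold on which the kernel will be built, and prove two lemmas on sheaves that are invariant under translation along the fibres.

\subsection{A manifold with two fibrations}

\begin{proposition}\label{prop:model}
Every deformation class with $b_2\ge5$ contains a projective manifold $X$ with Lagrangian fibrations $f_1,f_2\colon X\to\PP^n$ such that, with $\ell_i=c_1(f_i^*\cO(1))$:
\begin{enumerate}[(i)]
\item $\NS(X)_\QQ=\QQ\ell_1\oplus\QQ\ell_2$, and the K\"ahler cone is the positive cone;
\item the Hodge group of $T=\NS(X)_\QQ^\perp$ is $\SO(T)$;
\item the preimage under $f_i$ of every prime divisor is integral.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[\S\S2 and 4]{KV21}, there is a primitive isotropic sublattice of signature $(1,1)$ such that any manifold with this Picard lattice has K\"ahler cone equal to the positive cone. A very general such manifold satisfies (ii). Its two isotropic nef rays define Lagrangian fibrations \cite{EM26,OAI26a}, with base $\PP^n$ \cite{OAI26b}. A prime divisor that does not dominate the base of $f_i$ has class proportional to $\ell_i$, so a multiple of it is a pullback. Hence the preimage of a prime divisor is irreducible. It is reduced because there are no multiple fibres in codimension one \cite{KOS26,KV26}.
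\end{proof}

We keep this $X$ until the end of \S\ref{subsec:deform}. Until the end of \S\ref{sec:conv} we write $f\colon X\to B$ for $f_1$, and $L=f_2^*\cO(1)$, which is $f$-ample. Let $X^\circ\to B^\circ$ be the union of the smooth fibres, let $F$ be one of them, and put $\chi_L=\chi(F,L)$.

By Matsushita \cite{Mat00,Mat05}, $f$ is flat, all its fibres are Lagrangian, and $R^\bullet f_*\cO_X\cong\Omega_B^\bullet$ as graded algebras. The symplectic form vanishes on a resolution of any fibre $X_s$, hence so does the irreducible Hodge structure $T$. By \cite[8.2.7]{Del74},
\begin{equation}\label{eq:Tvanish}
T\longrightarrow\rH^2(X_s,\QQ)\quad\text{is zero for every }s\in B.
\end{equation}

\subsection{Translations}

Let $U\subset B$ be a ball. A form $\xi\in\Omega^1(U)$ defines a vertical vector field on $X_U$. Let $t_\xi$ be its time-one flow, and put $N_\xi=t_\xi^*L\otimes L^{-1}$. The flows commute and act trivially on $R^1f_*\cO_X$. Hence $N_\xi$ is the exponential of the class $\xi\lrcorner c_1(L)\in\rH^1(X_U,\cO)$, suitably normalized, and
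\[
N_{\xi+\eta}\cong N_\xi\otimes N_\eta,\qquad t_\eta^*N_\xi\cong N_\xi.
\]

By generic smoothness, $B$ has a finite stratification such that the image of $df$ at any point over a stratum $S$ contains the tangent space of $S$. Given $s\in S$, we choose a space $\fa$ of forms near $s$ that maps isomorphically to $T_s^*S$. No nonzero element of $\fa$ has a zero on $X_s$, when viewed as a vector field.

The following lemma adapts an argument of Mumford, used for compactified Jacobians by Arinkin \cite{Ari13}.

\begin{lemma}\label{lem:support}
Let $Z$ be a smooth projective variety with an action of $\fa$ and an equivariant morphism $\nu\colon Z\to X_s$. If $\cH\in\bdc(Z)$ satisfies $\cH\otimes\nu^*N_\xi\cong\cH$ for all $\xi\in\fa$, then its support has dimension at most $\dim Z-\dim\fa$.
\end{lemma}

\begin{proof}
Let $\theta_\xi$ be the holomorphic $1$-form on $Z$ conjugate to $\xi\lrcorner c_1(\nu^*L)\in\rH^1(Z,\cO)$. The functions $\theta_\xi(\eta)$ are constant. The Zariski closure of $\exp\fa$ in $\mathrm{Aut}^0(Z)$ has a closed orbit, which is an abelian variety. On it $\theta_\xi(\eta)$ is, up to a universal constant, the Hermitian form of $\nu^*L$. The kernel of this form is tangent to an abelian subvariety contracted by $\nu$, so the form is definite on $\fa$. Hence the $\theta_\xi$ span a space of dimension $\dim\fa$ at every point of $Z$.

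Let $Z'$ be a resolution of a component of the support. Some cohomology sheaf of the pullback of $\cH$ to $Z'$ has rank $r>0$. Taking determinants shows that $N_{r\xi}$ is trivial on $Z'$ for all $\xi$. So all $\theta_\xi$ vanish on $Z'$, which gives the bound.
\end{proof}

\subsection{General singular fibres}

Let $s$ be a general point of a divisorial component of the discriminant. Then $Y=X_s$ is reduced, connected and singular, and $\dim\fa=n-1$. For $\mu\in\QQ$, call a coherent sheaf $G$ on $Y$ \emph{$\mu$-homogeneous} if $t_\xi^*G\cong G\otimes N_{\mu\xi}$ for all $\xi\in\Omega^1(U)$.

\begin{lemma}\label{lem:RR}
If $G$ is $\mu$-homogeneous, then there are numbers $m(G)$ and $\delta(G)$ with
\[
\chi(G\otimes L^k)=m(G)(k+\mu)^n+\delta(G)(k+\mu)^{n-1}.
\]
If $\mu=0$ and $\delta(G)>0$, then $\rH^0(Y,G\otimes N_\xi)\ne0$ for some $\xi\in\fa$.
\end{lemma}

\begin{proof}
The flows have an open orbit in each component of $Y$. Each component of $\mathrm{Sing}(Y)$ is a single orbit, an abelian variety with Lie algebra $\fa$. Let $Z$ be an equivariant resolution of a component of $Y$ or of $\mathrm{Sing}(Y)$, with Albanese map $h\colon Z\to A_Z$. The flows act transitively on $A_Z$, and $Z$ contains a nonempty invariant closed subset of dimension at most $n-1$. So $\dim A_Z\le n-1$, and the proof of Lemma \ref{lem:support} shows that $\fa\cong\mathrm{Lie}(A_Z)$. The Hermitian form in that proof is an ample class $\theta_Z\in\NS(A_Z)_\QQ$. As a form on $\fa$ it can be computed on any orbit in $\mathrm{Sing}(Y)$ lying in the image of $Z$. Since $Y$ is connected, it does not depend on $Z$. We use it to measure volumes in $\fa$.

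Suppose first that $G$ is a $\mu$-homogeneous sheaf on $Z$. Each $R^ih_*(G\otimes L^k)$ is a semihomogeneous bundle, with Chern character $\rk\cdot\exp((k+\mu)\theta_Z)$ \cite{Muk78}. The alternating sum of the ranks has the form $m'(k+\mu)+\delta'$, because the fibres of $h$ have dimension at most one. This gives the formula, with $\delta(G)=\delta'\chi(\theta_Z)$.

For $\mu=0$, consider the perfect complex $\cH(G)$ on $\fa$ with fibres $R\Gamma(G\otimes N_\xi)$. The bundles $R^ih_*G$ are filtered by elements of $\Pic^0(A_Z)$. Each such element contributes, in degree $i+n-1$, the structure sheaf of a coset of the lattice $\ker(\fa\to\Pic^0(A_Z))$. This lattice has density $\chi(\theta_Z)$. So $\cH(G)$ has discrete support, and the alternating sum of the lengths of its cohomology has density $(-1)^{n-1}\delta(G)$.

These conclusions are additive in $G$. Any $\mu$-homogeneous sheaf on $Y$ is filtered by $\mu$-homogeneous sheaves on integral invariant subvarieties. For such a sheaf and the resolution $\nu$ of the subvariety, the cone of $G\to R\nu_*\nu^*G$ has $\mu$-homogeneous cohomology with smaller support. So the conclusions hold on $Y$.

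If $\rH^0(G\otimes N_\xi)=0$ for all $\xi$, then $\cH(G)$ has Tor-amplitude in $[1,n]$. Having discrete support on a manifold of dimension $n-1$, it has cohomology only in degree $n$. Thus $\delta(G)\le0$.
\end{proof}

\subsection{The LLV algebra}\label{subsec:LLV}

We recall some facts from \cite{Tae23}. Put $\widetilde\rH=\QQ\mathbf r\oplus\rH^2(X,\QQ)\oplus\QQ\mathbf s$, where $\mathbf r,\mathbf s$ are isotropic and $q(\mathbf r,\mathbf s)=-1$. The Looijenga--Lunts--Verbitsky algebra $\fg\cong\mathfrak{so}(\widetilde\rH)$ acts on $\rH^*(X,\QQ)$ and preserves the Mukai pairing. Cup product with $\lambda\in\rH^2$ is the element $e_\lambda$ given by $\mathbf r\mapsto\lambda$, $x\mapsto q(\lambda,x)\mathbf s$, $\mathbf s\mapsto0$. The subring $\SH(X)$ generated by $\rH^2$ is an absolutely irreducible submodule of multiplicity one, and it embeds in $\Sym^n\widetilde\rH$. We use two further facts.

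\begin{enumerate}[label=\textbf{(L\arabic*)}]
\item The Hochschild cohomology $\HH^2(X)$ acts on $\rH^*(X,\CC)$. Its general element is a Lefschetz operator for the Hochschild grading, and the resulting $\mathfrak{sl}_2$-triples generate $\fg_\CC$.
\item An equivalence $\Phi$ between projective hyper-K\"ahler manifolds determines a Hodge similitude $g$ between their spaces $\widetilde\rH$, up to a scalar. Conjugation by $\Phi^\rH$ acts on $\fg$ as conjugation by $g$, and $\Phi^\rH$ acts on $\SH$ as a rational multiple of $\Sym^ng$.
\end{enumerate}

\section{Azumaya algebras from reduction modulo \texorpdfstring{$p$}{p}}\label{sec:azumaya}

The aim of this section is the following theorem. Its algebras are analogues in mixed characteristic of the Frobenius-constant quantizations of Bezrukavnikov and Kaledin \cite{BeK08}. We obtain them from wildly ramified Brauer classes of the kind studied by Bright and Newton \cite{BN23}.

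\begin{theorem}\label{thm:azumaya}
Let $a\geq1$. For infinitely many primes $p\equiv1\pmod a$ and every integer $b$ prime to $p$, there is an Azumaya algebra $\cA$ of degree $p^n$ on $X$ such that:
\begin{enumerate}[(i)]
\item on every smooth fibre, $\cA$ is the endomorphism algebra of a simple semihomogeneous bundle with first Chern class $p^{n-1}b\,c_1(L)$;
\item $Rf_*\cA_0=0$;
\item for very general $s$ in a divisorial component of the discriminant, $\cA|_{X_s}$ is slope-semistable as a left module over itself.
\end{enumerate}
\end{theorem}

\subsection{Ordinary reduction}

Spread out $X$, $f$, $L$, $F$, the symplectic form and the discriminant over a smooth finitely generated ring $R_0\subset\CC$. After localizing, we may assume that the following hold in every geometric fibre:
\begin{itemize}
\item the Hodge numbers are those of $X$, the form is symplectic, and $\rH^2(\cO)$ generates $\rH^*(\cO)$;
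\item $R^\bullet f_*\cO=\Omega_B^\bullet$, the bundle $\Omega^1_B$ is simple, and $\Hom(\Omega_B^1,\Omega_B^2)=0$;
\item the divisorial components of the discriminant and their preimages remain integral.
\end{itemize}

For infinitely many $p\equiv1\pmod a$, there is a fibre $X_0$ over $k=\overline{\mathbb F}_p$ on which Frobenius acts bijectively on $\rH^2(\cO)$. This is the argument of \cite{BZ09}, which we recall. Fix a large prime $l>2b_2$. Specialize to a number field containing $\mu_{al}$ whose Galois group acts trivially on $\rH^2(\ZZ/l)$. At a good prime of degree one we have $p\equiv1\pmod{al}$, and the trace $t$ of Frobenius on $\rH^2$ is an integer with $|t|\le b_2p$ and $t\equiv b_2\pmod l$. If $p\mid t$, it follows that $t=b_2p$. If this held at almost all such primes, $\rH^2(\QQ_l(1))$ would have trivial semisimplification, contrary to its Hodge--Tate weights. When $p\nmid t$, the crystalline Frobenius has a unit eigenvalue, as required.

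Take such a $p$, large and prime to $\chi_L$. Lift the $k$-point to an embedding $R_0\to W(k)$. Let $K$ be a finite extension of $W(k)[1/p]$ containing a primitive $p$-th root of unity $\zeta$, with uniformizer $\varpi$. We enlarge $K$ when needed, and identify $\overline K$ with $\CC$ over $R_0$. We obtain a smooth projective model $\cX$ of $X$ over $\cO_K$ with special fibre $X_0$.

On $X_0$ we write $\cO^{1/p}$ for the Frobenius pushforward of $\cO$. The sheaves of locally exact and logarithmic $i$-forms are $\cB^i$ and $\nu(i)$, and $C$ is the Cartier operator.

\begin{lemma}\label{lem:wild}
The sheaf $\cB^1=\cO^{1/p}/\cO$ has no cohomology, and $\Br(X_0)$ is $p$-divisible. For $K$ large, there is $\alpha\in\rH^2(\cX_K,\mu_p^{\otimes2})$ whose image under the Bloch--Kato symbol map to $\rH^0(X_0,\nu(2))$ is a symplectic form $\sigma$.
\end{lemma}

\begin{proof}
Frobenius is bijective on $\rH^*(\cO)$, so $\cB^1$ is acyclic. By duality the volume form is not locally exact, hence $\rH^0(\cB^2)=0$. The sequence $0\to\nu(1)\to\Omega^1_{\rm cl}\xrightarrow{1-C}\Omega^1\to0$ now identifies $\rH^1(\nu(1))=\rH^2_{\rm fl}(\mu_p)$ with the fixed points of a $p$-linear operator on $\rH^1(\Omega^1)$. So its dimension is at most $b_2-2$.

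The slope $1$ has multiplicity $b_2-2$ in $\rH^2_{\rm crys}$, so $\rH^2_{\rm fl}(\ZZ_p(1))$ has rank $b_2-2$ \cite[II.5.5]{Ill79}. It therefore surjects onto $\rH^2_{\rm fl}(\mu_p)$. Thus every element of $\Br(X_0)[p]$ lifts to the Tate module, and $\Br(X_0)$ is $p$-divisible.

Let $M^j$ be the sheaves of nearby cycles of $\ZZ/p$ on $X_0$. By \cite[Corollary 1.4.1]{BK86}, $M^1$ has a finite filtration with quotients among $\nu(1)$, $\ZZ/p$, $\cO$ and $\cB^1$. The kernel of $M^2\to\nu(2)$ has one with quotients among $\nu(1)$, $\Omega^1$, $\cB^1$ and $\cB^2$. Hence
\[
h^2(\ZZ/p)\le1,\qquad h^1(M^1)\le b_2-2,\qquad\rH^0(M^2)\subset\rH^0(\nu(2)).
\]
For $K$ large, $\rH^2(\cX_K,\ZZ/p)$ has dimension at least $b_2$. By the Leray spectral sequence, some class has nonzero image in $\rH^0(\nu(2))$.
\end{proof}

\subsection{Local normal forms}

\begin{lemma}\label{lem:darboux}
After enlarging $K$, every point of $X_0$ has an \'etale neighbourhood in $\cX$ with units $x_i,y_i$ such that $\alpha=\sum_{i=1}^n\{x_i,y_i\}$ on its generic fibre.
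\end{lemma}

\begin{proof}
Let $R$ be the strict henselization of $\cX$ at a closed point. We first solve
\begin{equation}\label{eq:darboux}
\sigma=\sum_{i=1}^n\dlog x_i\wedge\dlog y_i
\end{equation}
in $R/\varpi$. Choose coordinates $u_i,v_i$ such that $x_i=1+u_i$ and $y_i=1+v_i$ solve it at the closed point. Give $u_i,v_i,du_i,dv_i$ weight one, and let $\tau$ be the term of lowest weight $w\ge3$ in the error. The error is fixed by $C$, and $C$ divides weights by $p$, so $C\tau=0$. Thus $\tau=d\sum(c_i\,dv_i-c_i'\,du_i)$ with $c_i,c'_i$ of weight $w-1$. Multiplying $x_i$ by $1+c_i$ and $y_i$ by $1+c_i'$ raises the weight of the error. This gives a formal solution. Since $d$ is linear over $p$-th powers, \eqref{eq:darboux} amounts to polynomial equations in the coefficients of $x_i,y_i$ in a basis of $R/\varpi$ over $(R/\varpi)^p$. Artin approximation gives a solution in $R/\varpi$. Lift it to $R$.

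Now work in $\overline R=R\otimes\cO_{\overline K}$, where all constants are $p$-th powers. For a nonzero nonunit $\pi\in\cO_{\overline K}$, let $V(\pi)\subset\rH^2(\overline R[1/p],\mu_p^{\otimes2})$ be generated by the symbols $\{1+\pi c,u\}$ with $c\in\overline R$ and $u\in\overline R^\times$. By \cite[Theorem 1.4]{BK86}, the error $\alpha-\sum\{x_i,y_i\}$ lies in $V(\varpi)$. There is a surjection
\[
\Omega^1_{\overline R/\cO_{\overline K}}/\pi\longrightarrow V(\pi)/V(\pi^2),\qquad c\dlog u\longmapsto\{1+\pi c,u\}.
\]
Indeed, the formula is biadditive and kills constants $u$. By the presentation of $\Omega^1$ in \cite[Lemma 4.2]{BK86}, it remains to note that $\{1+\pi u,u\}=\{1+\pi u,-\pi u\}=0$.

If the error lies in $V(\pi)$, write its class as the image of $\sum(c_i\dlog y_i-c_i'\dlog x_i)$. Multiplying $x_i$ by $1+\pi c_i$ and $y_i$ by $1+\pi c_i'$ moves the error into $V(\pi^2)$. The process stops, because $V(\pi)=0$ when $p^2\mid\pi$ by Hensel's lemma. By quasi-compactness one finite extension of $K$ suffices.
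\end{proof}

A \emph{quantization} is a locally free $\cO_\cX$-algebra $\cA$ such that $\cA/\varpi\cong\cO^{1/p}$ and $\cA[1/p]$ is an Azumaya algebra. We use the same word over the local rings of $\cX$. In Lemma \ref{lem:darboux} the $x_i,y_i$ reduce to a $p$-basis. So the tensor product of the algebras
\[
\cO\langle X_i,Y_i\rangle/(X_i^p-x_i,\ Y_i^p-y_i,\ X_iY_i-\zeta Y_iX_i)
\]
is a local quantization with Brauer class $\alpha$. It is unique in a strong sense.

\begin{lemma}\label{lem:unique}
Let $\cA$ and $\cA'$ be quantizations over a strict henselization $R$ of $\cX$ at a point of $X_0$. Every invertible $(\cA'[1/p],\cA[1/p])$-bimodule $P$ has a generator $m$ with $\cA'm=m\cA$.
\end{lemma}

\begin{proof}
The localization $\cA_{(\varpi)}$ is a field modulo $\varpi$. So it is the valuation ring of a division algebra, and consists of all elements integral over $R_{(\varpi)}$. The same holds for $\cA'$. Hence $\cA'_{(\varpi)}m=m\cA_{(\varpi)}$ for any nonzero $m\in P$. Then $\Lambda=P\cap m\cA_{(\varpi)}$ is an $(\cA',\cA)$-bimodule, reflexive over $R$, with $\End_\cA(\Lambda)=\cA'$. It suffices to show that $\Lambda$ is projective over the local ring $\cA$.

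If it is not, localize at a prime $\fm$ that is minimal among those where projectivity fails. Then $\varpi\in\fm$. Let $d$ be the height of $\fm$. The module $I=\Lambda/\varpi$ is torsion-free of rank one over the regular local ring $\cA/\varpi$ of dimension $d-1$, and invertible on the punctured spectrum. So $I$ is a proper ideal of finite colength, and $d\geq3$.

If $d\ge4$, then $\rH^2_\fm(I)=0$. So $\varpi$ is surjective on the module $\rH^2_\fm(\Lambda)$, which has finite length and therefore vanishes. This gives $\rH^1_\fm(I)=0$, a contradiction. If $d=3$, then $\Lambda$ has projective dimension one over $\cA$. So $\Ext^1_\cA(\Lambda,\Lambda)$ surjects onto $\Ext^1_\cA(\Lambda,\cA/\mathrm{rad})\ne0$. But restriction to the punctured spectrum embeds $\Ext^1_\cA(\Lambda,\Lambda)$ in $\rH^2_\fm(\cA')=0$.
\end{proof}

\subsection{Gluing}

\begin{proposition}\label{prop:glue}
There is a quantization $\cA$ on $\cX$. Moreover, for every line bundle $J$ over $\cO^{1/p}$ there are a quantization $\cA^J$ and an Azumaya algebra $\mathcal C$ on $\cX$ with
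\[
\mathcal C/\varpi\cong\cEnd_\cO(J),\qquad\mathcal C[1/p]\cong(\cA^J\otimes\cA^{\rm op})[1/p].
\]
\end{proposition}

\begin{proof}
Fix an Azumaya algebra $\mathcal D$ on $\cX_K$ of class $\alpha$. On \'etale neighbourhoods of points of $X_0$, consider pairs consisting of a quantization $\cA$ and an invertible $(\cA[1/p],\mathcal D)$-bimodule. By Lemmas \ref{lem:darboux} and \ref{lem:unique}, they form a gerbe on $X_0$. Its automorphism sheaves are $\cA[1/p]^\times=\varpi^\ZZ\times\cA^\times$. Divide them by the centre. The quotient $\cA^\times/\cO_\cX^\times$ is filtered by the images of the groups $1+\varpi^j\cA$. The first graded piece is $(\cO^{1/p})^\times/\cO^\times$, and all the others are $\cB^1$.

We construct a global object one step of the filtration at a time. The first obstruction is the image of a class in $\rH^2((\cO^{1/p})^\times)$. The map $\rH^2(\cO^\times)\to\rH^2((\cO^{1/p})^\times)$ is multiplication by $p$ on $\Br(X_0)$, which is surjective by Lemma \ref{lem:wild}. So this obstruction vanishes. The later ones lie in $\rH^2(\cB^1)=0$. We obtain compatible algebras $\cA/\varpi^j$, and Grothendieck's existence theorem gives $\cA$.

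Since $\rH^2(\cB^1)=0$, the class of $J$ in $\rH^1((\cO^{1/p})^\times/\cO^\times)$ likewise lifts to a formal torsor under $\cA^\times/\cO_\cX^\times$. Twisting $\cA$ through conjugation gives $\cA^J$. Twisting $\cEnd_\cO(\cA)$ through left multiplication on $\cA$ gives $\mathcal C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:azumaya}}

Let $\cA$ be any quantization. We use the same letter for its restriction to $X$.

\medskip\noindent\textbf{Step 1: semistability.}
Let $S$ be $B$ or a divisorial component of the discriminant. The local ring of its model at the generic point of the special fibre is a discrete valuation ring. Over this ring, a left ideal of $\cA$ on the generic fibre of $f^{-1}(S)\to S$ specializes to an ideal with the same Hilbert polynomial. The special fibre $Y$ is integral, and $\cO^{1/p}|_Y$ is filtered, as a module over itself, by copies of $\cO_Y^{1/p}$. So it is semistable. This proves (iii), and also semistability on a very general smooth fibre.

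\medskip\noindent\textbf{Step 2: the slope.}
As $p$ is large, the class of $\cA$ in $\rH^2(X,\mu_{p^n})$ lifts to an integral class. By \eqref{eq:Tvanish} it restricts to a multiple of $c_1(L)$ on smooth fibres. So on each of them $\cA=\cEnd(G)$ with $c_1(G)=p^n\mu\,c_1(L)$, where $\mu\in p^{-n}\ZZ$ is well defined modulo $\ZZ$.

By Riemann--Roch for Frobenius, $\ch(\cA)$ is a polynomial in the Chern classes of $X$, and these vanish on $F$. So on a very general fibre $G$ is semistable with zero discriminant. It is then filtered by stable projectively flat bundles $G'$ with $\ch(G')=\rk(G')e^{\mu c_1(L)}$ \cite[IV.4.1]{Nak04}. The integrality of $\chi(G')=\rk(G')\mu^n\chi_L$ shows that $p\mu\in\ZZ$, and that $G$ is stable if $\mu\notin\ZZ$.

Let $J$ be the Frobenius pushforward of $L^j$. As an $\cO$-module it has slope $jc_1(L)/p$. Let $\mu'$ be the slope attached to $\cA^J$. After enlarging $K$, the algebra $\mathcal C$ splits on the generic fibre of the smooth model of $F$, hence on the whole model. Comparing the slopes of a splitting bundle on the two fibres gives $(\mu'-\mu-j/p)c_1(L)\in\NS(F_0)$, where $F_0$ is the reduction of $F$. Since $p\nmid\chi_L$, we get $\mu'\equiv\mu+j/p$. Replacing $\cA$ by some $\cA^J$, we may therefore assume that $\mu=b/p$. Then $f_*\cA$ has rank one.

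\medskip\noindent\textbf{Step 3: direct images.}
The Bockstein spectral sequence of $Rf_*\cA$ with respect to $\varpi$ has
\[
E_1^i=R^if_*\cO^{1/p}=(\Omega^i_{B_0})^{1/p},\qquad E_\infty^i=(R^if_*\cA/\varpi\text{-power torsion})/\varpi,
\]
where $B_0=\PP^n_k$. Its differentials are derivations of degree one. They do not all vanish, since $f_*\cA$ has rank one. As $\End(\Omega^1)=k$ and $\Hom(\Omega^1,\Omega^2)=0$, the first nonzero differential is a nonzero multiple of the de Rham differential.

By the Cartier isomorphism, the next page is $\Omega^\bullet_{B_0}$, which is locally free of rank $\binom ni$ in degree $i$. On the other hand $E_\infty^i$ has rank at least $\binom ni$, because $\cO_X$ is a summand of $\cA$ on $X$. So all later differentials vanish generically, and hence everywhere. Therefore $R^if_*\cA$ is locally free of rank $\binom ni$ on $B$. Its summand $R^if_*\cA_0$ must vanish, which is (ii).

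By base change, on every smooth fibre $G$ is simple and $h^1(\cEnd\,G)=n$. It is then semihomogeneous by \cite[Theorem 5.8]{Muk78}. This proves (i).\qed

\section{Convolution along the fibres}\label{sec:conv}

We now extend an autoequivalence of the smooth fibres of $f$ to all of $X$.

The fibration $X^\circ\to B^\circ$ is a torsor under an abelian scheme $A$, and $L$ gives a polarization $\phi_L\colon A\to\widehat A$. Let $a>0$ be sufficiently divisible, so that $a\phi_L^{-1}$ is induced by a symmetric line bundle $\widehat L$ on $\widehat A$. Let $W$ be the vector bundle on $A$ that is the Fourier--Mukai transform of $\widehat L^{-1}$.

By \cite{Muk78,Muk81}, on each fibre $W$ is symmetric, simple and semihomogeneous of slope $c_1(L)/a$, with $\chi(W)=1$. In particular it is slope-stable. Convolution with $W$ is an autoequivalence that acts unipotently on cohomology. For $t>0$, it sends a semihomogeneous bundle of rank $r$ and slope $tc_1(L)$ to one of rank $r(1+at)^n$ and slope $\frac t{1+at}c_1(L)$. Its kernel on $X^\circ\times_{B^\circ}X^\circ$ is the pullback $\scK^\circ$ of $W$ by $(x,y)\mapsto y-x$.

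\subsection{Extension in codimension one}

\begin{proposition}\label{prop:codim1}
The sheaf $\scK^\circ$ extends to a torsion-free $S_2$ sheaf $\scK$ on $X\times_BX$ whose integral functor $\Phi$ is an equivalence over an open set $B'\subset B$ with complement of codimension at least two. Locally on $B$,
\begin{equation}\label{eq:equiv}
(t_\xi\times t_\xi)^*\scK\cong\scK,\qquad(1\times t_{a\xi})^*\scK\cong\scK\otimes(N_{-\xi}\boxtimes N_\xi).
\end{equation}
\end{proposition}

\begin{proof}
Consider the relative moduli space of Gieseker semistable sheaves on the fibres of $f$ with Hilbert polynomial $\chi(W\otimes L^k)=(1+ak)^n$. The constant term is $1$, so all these sheaves are stable and there is a universal family $\scU$ \cite[\S4.6]{HL10}. The family $\scK^\circ$ embeds $X^\circ$ in this space. Let $M$ be its closure. The flows act on $M$. They lift to a functorial log resolution $\widetilde M$ of the graph of $X\dashrightarrow M$ and the preimage of the discriminant.

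The relations \eqref{eq:equiv} hold on smooth fibres, and they extend to the pullback of $\scU$ to $\widetilde M$. Indeed, both sides of each relation are families of stable sheaves with the same classifying map, so they differ by a line bundle on $\widetilde M_U$. This line bundle depends holomorphically on $\xi$, and is trivial for $\xi=0$ and on smooth fibres. It is therefore trivial, because the first direct image of $\cO_{\widetilde M}$ on $B$ is $R^1f_*\cO_X$, which is torsion-free.

Let $s$ be general in a divisorial component of the discriminant, and $m\in M_s$. The components $Z$ of $\widetilde M_s$ are smooth of dimension $n$. By \eqref{eq:equiv}, the complex on $Z$ with fibres $R\!\Hom_X(\scU_m,\scU_z)$ is invariant under tensoring with $N_\xi$. By Lemma \ref{lem:support}, its support has dimension at most one. Hence over a suitable $B'$, the locus
\[
\{(m,m')\in M\times M:\Ext_X^*(\scU_m,\scU_{m'})\neq0\}
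\]
has dimension at most $(n-1)+n+1=2n$.

We apply the criterion proved in \cite[\S\S5--7]{BKR01}; see also \cite[\S6]{BM02}. It concerns a flat family of simple sheaves on a smooth variety with trivial canonical bundle, parametrized by an integral variety $M$ of the same dimension. The Kodaira--Spencer maps must be injective, and distinct members must admit no nonzero morphisms. If the above locus has dimension at most $\dim M+1$, then $M$ is smooth and the family gives an equivalence. All of this holds over $B'$.

Comparing the two adjoints of the equivalence shows that $M_{B'}$ has trivial canonical bundle. So $X_{B'}\dashrightarrow M_{B'}$ is an isomorphism in codimension one. The transform of a relatively ample divisor on $M_{B'}$ is relatively ample by Proposition \ref{prop:model}(i), so this map is an isomorphism.

We normalize $\scU$ to extend $\scK^\circ$. It is flat over $X_{B'}$ with pure fibres, the general one locally free, so it is $S_2$. Its direct image $\scK$ on the integral scheme $X\times_BX$ is coherent and $S_2$. The relations \eqref{eq:equiv} extend across codimension two.
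\end{proof}

The conclusions of Proposition \ref{prop:codim1} also hold for the transpose of $\scK$. We use nothing else about $\scK$ below, so every statement applies to the transpose too.

\subsection{Images of line bundles}

\begin{proposition}\label{prop:rigid}
For infinitely many $b>0$, the object $E=\Phi(L^b)$ is a vector bundle with $Rf_*\cEnd_0(E)=0$.
\end{proposition}

\begin{proof}
Take a large prime $p=1+ab$ and an algebra $\cA$ as in Theorem \ref{thm:azumaya}. Then $E=\pr_{2*}(\scK\otimes\pr_1^*L^b)$ is a reflexive sheaf of rank $p^n$. From \eqref{eq:equiv} we get
\begin{equation}\label{eq:E}
E\otimes N_\xi\cong\Phi(L^b\otimes N_{p\xi}),\qquad t_{p\xi}^*E\cong E\otimes N_{b\xi}.
\end{equation}
We shall prove that, locally on $B$, $E$ is a vector bundle with endomorphism algebra $\cA$.

\medskip\noindent\textbf{Step 1: stability on general singular fibres.}
Let $s$ be very general in a divisorial component of the discriminant. The singular locus of $E$ has codimension at least three and is invariant under the flows, whose orbits on $X_s$ have dimension at least $n-1$. So it misses $X_s$. The bundle $E_s=E|_{X_s}$ is $\mu$-homogeneous for $\mu=b/p$. Its Hilbert polynomial is $\chi_L(pk+b)^n$, so $\delta(E_s)=0$.

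By \eqref{eq:E} and the equivalence over $B'$, we have $\Hom(E_s,E_s\otimes N_\xi)=\rH^0(X_s,N_{p\xi})$. Since $X_s$ is reduced and connected, every nonzero such map is an isomorphism.

If $E_s$ is not slope-semistable, its maximal destabilizing subsheaf $G$ is $\mu$-homogeneous with $\delta(G)>0$. Now $E_s^\vee\otimes G$ is $0$-homogeneous. Since $c_1(E)$ is numerically $p^n\mu\,c_1(L)$ on $X_s$, we have $\delta(E_s^\vee\otimes G)=p^n\delta(G)>0$. Lemma \ref{lem:RR} gives a nonzero map $E_s\to G\otimes N_\xi$, a contradiction.

Next let $G$ be the saturation of the sum of all slope-stable subsheaves of $E_s$ of the same slope. It is $\mu$-homogeneous with $\delta(G)=0$. It descends to the generic point of the component of the discriminant, so by Proposition \ref{prop:model}(iii) it has the same rank $r$ on every component of $X_s$. Then $\chi(G)=r\chi_Lb^n/p^n$, which forces $r=p^n$. So $E_s$ is polystable outside codimension two. Being $S_2$ and simple, it is slope-stable.

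\medskip\noindent\textbf{Step 2: comparison on smooth fibres.}
Now let $s\in B$ be arbitrary, let $U$ be a small ball around it, and put $U^\circ=U\cap B^\circ$. Take $F$ over $U^\circ$. With rational coefficients:
\begin{itemize}
\item a class in $\rH^2(X)$ that vanishes on $F$ vanishes on $X_U$, by \eqref{eq:Tvanish};
\item the map $\rH^1(X_U)\to\rH^1(F)^{\pi_1(U^\circ)}$ is onto, by \cite[6.2.9]{BBD82}.
\end{itemize}
The map $f$ has finitely many local topological types. So for large $p$ and all $s$, the first statement holds modulo $p^n$, and every invariant class in $\rH^1(F,\ZZ/p^{n-1})$ comes from $\rH^1(X_U,\ZZ)$.

The first statement shows that $\cA|_{X_U}=\cEnd(G)$ for a vector bundle $G$ with $\det G=\det E$. On a smooth fibre, $G$ and $E$ are simple semihomogeneous bundles with the same determinant. By \cite{Muk78} they differ by an element of $\Pic^0[p^n]$, which is unique modulo $\Pic^0[p]$ by \eqref{eq:E}. This defines an invariant class in $\rH^1(F,\ZZ/p^{n-1})$. After twisting $G$ by a torsion line bundle on $X_U$, we may therefore assume that $G$ and $E$ are isomorphic on all smooth fibres over $U$.

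\medskip\noindent\textbf{Step 3: conclusion.}
The sheaf $f_*\mathcal Hom(E,G)$ on $U$ is reflexive of rank one, hence free. A generator $u\colon E\to G$ is an isomorphism over $U^\circ$. Since preimages of prime divisors are reduced, $u$ is nonzero on a very general fibre over each divisorial branch of the discriminant. There $E$ is stable and $G$ is semistable of the same slope, so $u$ is injective on that fibre. Hence $u$ is an isomorphism in codimension one, and everywhere by reflexivity. Theorem \ref{thm:azumaya}(ii) finishes the proof.
\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{thm:conv}
The sheaf $\scK$ is flat over both factors, and $\Phi$ is an autoequivalence of $\bdc(X)$.
\end{theorem}

\begin{proof}
For $b\gg0$, the fibre of $\Phi(L^b)$ at any $y$ has dimension $\chi(\scK|_{X\times y}\otimes L^b)$. By Proposition \ref{prop:rigid}, these Hilbert polynomials do not depend on $y$. So $\scK$ is flat over the second factor, and likewise over the first.

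Take $b$ large as in that proposition. The map $L^{-b}\boxtimes E\to\scK$ is surjective. So for every $s\in B$ the sheaf $\scK_s$ on $X_s\times X_s$ satisfies
\begin{equation}\label{eq:simple}
\End(\scK_s)\subset\End(E|_{X_s})=\rH^0(X_s,\cO)=\CC.
\end{equation}

The two adjoints of $\Phi$ have the same kernel $\scK^\dagger$. The unit and the counit give maps $\cO_\Delta\to\scK^\dagger\circ\scK\to\cO_\Delta$, both invertible over $B'$. Their composite is thus a nonzero scalar, and
\[
\scK^\dagger\circ\scK=\cO_\Delta\oplus\scQ
\]
with $\scQ$ supported over $B\setminus B'$. We show that $\scQ=0$.

\medskip\noindent\textbf{Step 1: $\scQ$ is a sheaf.}
The fibres of $\scK^\dagger\circ\scK$ are the complexes $R\!\Hom(\Phi\cO_{x'},\Phi\cO_x)[2n]$. The objects $\Phi\cO_x$ are sheaves, so $\scQ$ has Tor-amplitude in $[-2n,0]$. Over a stratum of dimension $d$, apply \eqref{eq:equiv} and Lemma \ref{lem:support} to equivariant resolutions of the components of the fibres. This shows that the support has dimension at most $d+n+(n-d)=2n$. As $X\times X$ has dimension $4n$, the complex $\scQ$ is concentrated in degree zero.

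\medskip\noindent\textbf{Step 2: deformations of $\scK$.}
Let $\mathcal G$ be the derived pushforward of $R\mathcal Hom(\cO_\Delta,\scQ)$ to $B$. By adjunction and flatness, its fibre at $s$ is a summand of $R\!\Hom(\scK,\scK_s)$, and the complementary summand contains the restriction map. By \eqref{eq:simple}, $\mathcal G$ has Tor-amplitude in degrees $\ge1$. Its support has codimension at least two, so its cohomology sheaves lie in degrees $\geq3$. Thus $\Ext^2(\cO_\Delta,\scQ)=0$. This means that
\[
\HH^2(X)\longrightarrow\Ext^2(\scK,\scK)
\]
is an isomorphism for the first factor. The same argument applies to the second.

\medskip\noindent\textbf{Step 3: $\scQ$ vanishes.}
By Step 2, the kernel of $\HH^2(X)\oplus\HH^2(X)\to\Ext^2(\scK,\scK)$ is the graph of an isomorphism. A class in $\HH^2$ that acts as zero on an object annihilates its Mukai vector \cite{Hua21}; see also \cite[\S3]{Bec25}. By (L1), a general element of the graph is a Lefschetz operator on both factors. It annihilates $v(\scK)$, which has Hochschild degree zero, so its whole $\mathfrak{sl}_2$-triple annihilates $v(\scK)$.

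Hence for every $x\in\fg_\CC$ there is $x'\in\fg_\CC$ with $\Phi^\rH x=x'\Phi^\rH$. Taking adjoints for the Mukai pairing, we see that the action of $v(\scK^\dagger\circ\scK)$ on even cohomology commutes with $\fg$. So $v(\scQ)$ acts on $\SH(X)$ by a scalar. It kills the class of a general point, so the scalar is zero. In particular $\int v(\scQ)\,(h^i\boxtimes h^j)=0$ for an ample class $h$ and all $i,j$. As $\scQ$ is a sheaf, it vanishes.

Applying the same argument to the transpose gives $\scK\circ\scK^\dagger=\cO_\Delta$.
\end{proof}

\subsection{The action on cohomology}

Identify the orthogonal complement of $T$ in $\widetilde\rH$ with $\QQ^2\otimes\QQ^2$ by
\[
\mathbf r=x\otimes x,\qquad\ell_1=y\otimes x,\qquad\ell_2=x\otimes y,\qquad q(\ell_1,\ell_2)\,\mathbf s=y\otimes y.
\]
The quadratic form becomes a multiple of the determinant, and $e_{\ell_i}$ acts on the $i$-th factor by $x\mapsto y\mapsto0$. Let $P_a$ be the map $x\mapsto x$, $y\mapsto ax+y$.

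\begin{lemma}\label{lem:action}
The similitude attached to $\Phi$ can be taken to be $g=\mathrm{id}_T\oplus(u\otimes P_a)$, where $u$ is unipotent and fixes $y$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:model}(ii), $g$ is a scalar on $T$. We scale it to be the identity there, so that it is an isometry. Since $\Phi$ is $B$-linear, $g$ commutes with $e_{\ell_1}$. So it equals $u\otimes P$ on $T^\perp$, with $u$ as stated and $P\in\mathrm{SL}_2(\QQ)$.

A semihomogeneous bundle of slope $t\ell_2$ on $F$ has Mukai vector proportional to $\ell_1^ne^{t\ell_2}$, which corresponds to $(y\otimes(x+ty))^n$. As $\Phi$ replaces $t$ by $t/(1+at)$, we get $P=\epsilon P_a$ with $\epsilon=\pm1$.

Write $\Phi^\rH=c\Sym^ng$ on $\SH(X)$. Then $1\in\rH^0$ and $T\subset\rH^2$ lie in the generalized eigenspaces for $c\epsilon^n$ and $c\epsilon^{n-1}$. Both have nonzero restriction to $X^\circ$. On $\rH^*(X^\circ)$ the kernel acts unipotently, by the Leray spectral sequence. Hence $\epsilon=1$.
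\end{proof}

\section{A locally free Fourier--Mukai kernel}\label{sec:bundle}

In this section we compose the equivalences attached to the two fibrations, and show that the resulting kernel is a stable vector bundle.

Let $\Phi_i$, with kernel $\scK_i$, be given by Theorem \ref{thm:conv} for $f_i$ and a sufficiently divisible integer $a_i$. The kernel of $\Phi_1\circ\Phi_2$ is
\[
\scV=\pr_{13*}(\pr_{12}^*\scK_2\otimes\pr_{23}^*\scK_1).
\]
The tensor product is underived by flatness. Its support is finite and flat over $X\times X$, because $(f_2,f_1)\colon X\to\PP^n\times\PP^n$ is finite. Both factors are $S_2$, and are flat over the middle copy of $X$ with Cohen--Macaulay generic fibre. By additivity of depth the product is $S_2$, so $\scV$ is a reflexive sheaf.

Let $\psi$ be the reflection of $\rH^2(X,\QQ)$ in $a_1\ell_1+a_2\ell_2$, and put $\phi=\phi_{a_1,a_2}=-\psi$. Thus
\begin{equation}\label{eq:phi}
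\phi|_T=-\mathrm{id},\qquad\phi(\ell_1)=\frac{a_2}{a_1}\ell_2,\qquad\phi(\ell_2)=\frac{a_1}{a_2}\ell_1.
\end{equation}
It is a Hodge isometry preserving the K\"ahler cone.

\subsection{Chern classes and stability}

\begin{lemma}\label{lem:invariant}
The class $c_2(\cEnd\,\scV)$ is annihilated by $z\otimes1+1\otimes\phi z\phi^{-1}$ for all $z\in\mathfrak{so}(\rH^2(X,\QQ))\subset\fg$.
\end{lemma}

\begin{proof}
Let $w_a$ be the map $x\mapsto-y/a$, $y\mapsto ax$. Then $P_a=u_aw_au_a$, where $u_a(x)=x+y/a$ and $u_a(y)=y$. By Lemma \ref{lem:action}, the isometry attached to $\Phi_1\circ\Phi_2$ has the form
\[
\exp(e_\lambda)\circ w\circ\exp(e_{\lambda'}),\qquad w=\mathrm{id}_T\oplus(w_{a_2}\otimes w_{a_1}),
\]
with $\lambda,\lambda'\in\NS(X)_\QQ$. The isometry $w$ preserves $\rH^2$ and restricts to $\psi$ on it. So $v(\scV)\cdot(e^{-\lambda'}\boxtimes e^{-\lambda})$ is annihilated by the stated operators. These are graded derivations that annihilate the Todd class, and the claim follows.
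\end{proof}

\begin{lemma}\label{lem:stable}
For $\omega$ in a nonempty open subset of the K\"ahler cone, $\scV$ is slope-stable with respect to $\pr_1^*\omega+\pr_2^*\phi(\omega)$.
\end{lemma}

\begin{proof}
For general $x$ we have $\scV_x=\Phi_1(W')$, where $W'$ is a slope-stable bundle on the smooth fibre $F'$ of $f_2$ through $x$. The restriction of $\Phi_1$ to sheaves on $F'$ is exact, by flatness and finiteness, and it preserves torsion-freeness. Testing on $\cO_{F'}$ and on general divisors of $F'$ gives
\begin{equation}\label{eq:c1}
c_1(\Phi_1G)=\rk(G)\,c_1(\Phi_1\cO_{F'})+\rk(W)\,\bigl(c_1(G)\cdot\ell_1^{n-1}\bigr)\,\ell_1.
\end{equation}

On the geometric generic fibre of $f_1$, the sheaf $\scV_x$ is the sum of the bundles $W'_z\otimes W(\,\cdot-z)$ over the points $z$ of $F'$ in that fibre. The translates of $W$ are stable, of equal slope, and pairwise non-isomorphic. So a saturated subsheaf of $\scV_x$ with the same fibre slope is $\Phi_1G$ for a saturated subsheaf $G\subset W'$.

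Let $S\subset\scV_x$ be saturated of intermediate rank, and write
\[
c_1(S)/\rk S-c_1(\scV_x)/\rk\scV_x=c\,\ell_1+c'\ell_2.
\]
By the above and \eqref{eq:c1}, either $c'<0$, or $c'=0$ and $c<0$. The denominators are bounded, and $c+c'$ is bounded above. Hence $\scV_x$ is stable for $\ell_1+\varepsilon\ell_2$ when $\varepsilon>0$ is small. Symmetrically, the restriction of $\scV$ to a general $X\times y$ is stable for $\ell_2+\varepsilon\ell_1$.

The slope of a sheaf on $X\times X$ is a positive combination of its slopes on the two general slices. Stability on $X$ depends only on the projection of the K\"ahler class to $\NS(X)_\RR$. In view of \eqref{eq:phi}, any $\omega$ near $\ell_2+\varepsilon\ell_1$ will do.
\end{proof}

\subsection{Local freeness}

We use the following results of Verbitsky \cite{Ver96}, \cite[\S3]{Ver99}; see also \cite[\S6]{Mar20}. Let $\scV$ be a slope-stable reflexive sheaf, possibly twisted, on a compact manifold with a hyper-K\"ahler metric. Suppose that $c_2(\cEnd\,\scV)$ is $\mathrm{SU}(2)$-invariant.
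\begin{enumerate}[label=\textbf{(V\arabic*)}]
\item The admissible Hermite--Einstein connection on $\cEnd\,\scV$ is hyperholomorphic, and the singular locus of $\scV$ is analytic for every induced complex structure.
\item If $\scV$ is locally free, this connection makes $\PP(\scV)$ a holomorphic projective bundle for every induced complex structure.
\item The dimensions of the cohomology groups of a hyperholomorphic bundle do not depend on the induced complex structure.
\end{enumerate}

\begin{proposition}\label{prop:free}
The sheaf $\scV$ is locally free.
\end{proposition}

\begin{proof}
Give the two factors the hyper-K\"ahler metrics of classes $\omega$ and $\phi(\omega)$, and identify their twistor spheres by $\phi$. The two copies of $\mathfrak{su}(2)$ lie in $\mathfrak{so}(\rH^2(X,\RR))$ and are conjugate under $\phi$. So (V1) applies, by Lemmas \ref{lem:invariant} and \ref{lem:stable}. In particular the slices of $\mathrm{Sing}(\scV)$ by the two factors are symplectic at their smooth points.

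Let $Z_i\subset X\times X$ be the locus where $\scK_i$ is not Cohen--Macaulay. By additivity of depth, $\mathrm{Sing}(\scV)=\Sigma_1\cup\Sigma_2$, where
\begin{align*}
\Sigma_2&=\{(x,y):f_1(y)=f_1(m)\text{ for some }(x,m)\in Z_2\},\\
\Sigma_1&=\{(x,y):f_2(x)=f_2(m)\text{ for some }(m,y)\in Z_1\}.
\end{align*}
Suppose that this set is nonempty. Near a general point $(x,y)$ of one of its components, it coincides with one of the $\Sigma_i$, say $\Sigma_2$. Since $\scK_2$ is flat over the first factor, the slice of $Z_2$ at $x$ is the non-Cohen--Macaulay locus of the $n$-dimensional sheaf $\Phi_2\cO_x$. It has dimension less than $n$. So near $y$, the slice of $\mathrm{Sing}(\scV)$ at $x$ is the preimage under $f_1$ of a proper closed subset of $\PP^n$.

Choose a smooth point of this slice that is also a smooth point of its reduced fibre. The tangent space there is symplectic and contains a Lagrangian subspace. It is therefore the whole tangent space of $X$, a contradiction.
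\end{proof}

\section{Derived isogeny and Hodge isometry}\label{sec:isogeny}

We now transport $\scV$ through the deformation class and prove the results of the introduction.

\subsection{Deformation of the kernel}\label{subsec:deform}

Put $\Lambda=\rH^2(X,\ZZ)$, and let $\mathfrak M$ be the component of the moduli space of marked manifolds that contains $X$. Let $\mathrm O^+(\Lambda_\QQ)$ be the group of isometries preserving the orientation of positive three-spaces. For $g$ in this group, call $(Y,Z)\in\mathfrak M\times\mathfrak M$ a \emph{$g$-pair} if $g$ maps the period of $Y$ to that of $Z$, and some K\"ahler class of $Y$ to a K\"ahler class of $Z$. Each such class determines a twistor line of $g$-pairs.

\begin{proposition}\label{prop:deform}
Let $(Y,Z)$ be a projective $\phi_{a_1,a_2}$-pair. Then there is an equivalence $\bdc(Y,\alpha)\simeq\bdc(Z,\beta)$ whose kernel is a twisted vector bundle.
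\end{proposition}

\begin{proof}
We follow \cite[\S5]{Mar24} and \cite{KK23}. The pair $(X,X)$ is a $\phi$-pair, and a very general twistor line through any $\phi$-pair contains pairs with trivial Picard groups. Any two periods with trivial Picard group are joined by a chain of twistor lines meeting at such periods. Over these periods the point of $\mathfrak M$ is unique and its K\"ahler cone is the positive cone, so the chain and its image under $\phi$ lift to $\mathfrak M$. Hence $(X,X)$ is joined to $(Y,Z)$ by twistor lines of $\phi$-pairs that meet at pairs with trivial Picard groups. We can take the first K\"ahler class as in Lemma \ref{lem:stable}.

By Proposition \ref{prop:free} and (V2), $\scV$ deforms along the first line as a stable twisted bundle. Where two lines meet, every subsheaf has the same slope, because the Picard group is trivial. So the bundle has no subsheaf of intermediate rank there, and is stable for every K\"ahler class. Lemma \ref{lem:invariant} persists under parallel transport. We can thus continue along the chain to a twisted bundle $\scV'$ on $Y\times Z$. It is algebraic by GAGA, and its twist has the form $\alpha^{-1}\boxtimes\beta$ since both factors are simply connected.

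Along each line, the bundles $\scV_y^\vee\otimes\scV_{y'}$ are hyperholomorphic. By (V3), $\scV'$ inherits from $\scV$ the properties
\[
\Hom(\scV'_y,\scV'_y)=\CC,\qquad\Ext^*(\scV'_y,\scV'_{y'})=0\quad(y\neq y').
\]
The canonical bundles are trivial, so $\scV'$ gives an equivalence by \cite[Theorem 3.2.1]{Cal00}.
\end{proof}

We use the global Torelli theorem in the following form \cite[Theorems 1.3 and 5.16]{Mar11}. For every period and every very general class in its positive cone, there is exactly one point of $\mathfrak M$ with that period on which the class is K\"ahler. So every $Y\in\mathfrak M$ belongs to a $g$-pair $(Y,Z)$. If $Y$ is projective, then $Z$ carries a rational $(1,1)$-class of positive square, and is projective too. Theorem \ref{thm:partner} follows.

\subsection{Proof of Theorem \ref{thm:main}}

Let $\mathcal G$ be the set of $g\in\mathrm O^+(\Lambda_\QQ)$ such that the members of every projective $g$-pair are derived isogenous. By the Torelli theorem, $\mathcal G$ is a subgroup, and it contains the monodromy group $\Gamma$. The latter has finite index in $\mathrm O(\Lambda)$ \cite[Theorem 8.2]{BL22}.

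\medskip\noindent\textbf{Step 1: the group $\mathcal G$.}
By Proposition \ref{prop:deform}, $\mathcal G$ contains all $\phi_{a_1,a_2}$. Multiplying two of them, we see from \eqref{eq:phi} that it contains
\[
r_t\colon\quad\ell_1\mapsto t\ell_1,\qquad\ell_2\mapsto t^{-1}\ell_2,\qquad r_t|_T=\mathrm{id}
\]
for every rational $t>0$. For $v\in T$, some power of the Eichler transvection $E(\ell_i,v)$ lies in $\Gamma$, and conjugation by $r_t$ multiplies $v$ by $t^{\pm1}$. So $\mathcal G$ contains all $E(\ell_i,v)$. These generate the kernel of the spinor norm on $\SO(\Lambda_\QQ)$ \cite[\S6.4]{HO89}. As $r_t$ has spinor norm $t$, we get
\[
\SO^+(\Lambda_\QQ)\subset\mathcal G.
\]
Moreover $\det\phi=(-1)^{b_2+1}$. So $\mathcal G=\mathrm O^+(\Lambda_\QQ)$ in cases (a) and (c).

\medskip\noindent\textbf{Step 2: proof of (1).}
From now on $X$ and $Y$ are the manifolds in the statement. Mark them so that they lie in $\mathfrak M$. One of $\pm\varphi$ becomes an element $g\in\mathrm O^+(\Lambda_\QQ)$. In case (d) we can choose the markings so that $\det g=1$. In case (b) we achieve this by composing, if necessary, with the reflection in a divisor class of negative square. So $g\in\mathcal G$ in all four cases.

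The group $\SO^+(\NS(X)_\QQ)$, extended by the identity, lies in $\SO^+(\Lambda_\QQ)$ and fixes the period of $X$. It is dense in its real form, which is transitive on the rays of the positive cone of $\NS(X)_\RR$. So it contains an element $h$ such that $gh$ sends an ample class of $X$ to an ample class of $Y$. Then $(X,Y)$ is a $gh$-pair, and $X$ and $Y$ are derived isogenous.

\medskip\noindent\textbf{Step 3: proof of (2).}
A twisted equivalence has a kernel \cite{CS07}. Lift the Brauer classes to $\mu_r$-gerbes. The kernel then has a rational Mukai vector of Hodge type. The twist on the square of each variety is canonically trivial on the formal neighbourhood of the diagonal, so it does not change Hochschild cohomology, Hochschild homology, or the action of the one on the other.

A derived isogeny therefore gives an isomorphism $\HH^*(X)\cong\HH^*(Y)$ and a compatible rational isometry of cohomology groups. These are the only inputs in Taelman's proof of (L2). We get a Hodge similitude $g\colon\widetilde\rH(X)\to\widetilde\rH(Y)$, with multiplier $\lambda$ say, such that $c\Sym^ng$ is an isometry on $\SH$ for some $c\in\QQ^\times$.

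The Fujiki constants of $X$ and $Y$ agree, so $c^2\lambda^n=1$. Their discriminants agree, so $\lambda^{b_2}$ is a square. If $n$ or $b_2$ is odd, then $\lambda$ is a square, and we can scale $g$ to an isometry. Its restriction to the transcendental parts extends, by Witt's theorem, to a Hodge isometry $\rH^2(X,\QQ)\cong\rH^2(Y,\QQ)$.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:known}]
For $\mathrm{OG6}$ and $\mathrm{OG10}$, $b_2$ is even and $n$ is odd. For $\mathrm{K3}^{[n]}$ and $\Kum_n$, $b_2$ is odd, and the reflection in the exceptional divisor of the Hilbert--Chow morphism is a monodromy operator \cite[\S6]{Mar11}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kummer}]
We have $\rH^2(\Kum_n(A),\QQ)=\rH^2(A,\QQ)\oplus\langle-2n-2\rangle$, with algebraic second summand. By Corollary \ref{cor:known} and Witt cancellation, the two varieties are derived isogenous if and only if $\rH^2(A,\QQ)$ and $\rH^2(A',\QQ)$ are Hodge isometric. By \cite[\S1.2]{LZ25}, this is equivalent to the existence of a principal isogeny.
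\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chow}]
A $\mu_r$-gerbe has the same rational Chow groups as its base. By Grothendieck--Riemann--Roch, the Mukai vectors of a twisted kernel and of its inverse are therefore mutually inverse correspondences. Compose them along the chain. It follows that each of the two motives is a summand of a finite sum of Tate twists of the other.
\end{proof}

\end{document}
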